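\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\proof}{\noindent {\bf Proof.} }
\newcommand{\qed}{\quad $\Box$\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\bdd}{\partial}
\newcommand{\Int}{{\rm Int}\,}

\begin{document}
\title{Conway spheres and exceptional surgery \\ on hyperbolic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\footnotetext[1]{Mathematics subject classification: {\em Primary 57K10, 57K30.}}
\footnotetext[2]{Keywords and phrases: Dehn surgery, Seifert fibered
manifolds, Conway spheres, tangles, Montesinos knots}

\begin{abstract}
We show that a hyperbolic knot in $S^3$ with an essential Conway sphere
has no Seifert fibered surgery, and that the exceptional surgeries on
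such knots are exactly the $(m+n)/2$ surgeries on an explicit infinite
family $K_{m,n}$. Consequently Wu's theorem on Seifert fibered surgery
on Montesinos knots extends to cyclic unions of three arbitrary tangles,
and its inequality is not needed once one of the tangles is not rational.
\end{abstract}

\section{Introduction}

A nontrivial Dehn surgery on a hyperbolic knot is {\it exceptional\/} if
the resulting manifold is not hyperbolic. Wu [Wu4] proved that a
hyperbolic Montesinos knot
$K(\frac{p_1}{q_1},\frac{p_2}{q_2},\frac{p_3}{q_3})$ with
$\sum \frac1{q_i-1}\le 1$ has no atoroidal Seifert fibered surgery. The
remaining Montesinos knots have since been dealt with by Wu [Wu5, Wu6],
Meier [Me], and Ichihara and Masai [IM]. Together with [BW, Wu1, Wu2,
Wu3], these papers determine all exceptional surgeries on arborescent
knots. Here we ask what happens when the tangles are no longer required
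to be rational, or even arborescent.

This leads to knots with an {\it essential Conway sphere}, that is, a
sphere which meets the knot transversely in four points and whose
intersection with the knot exterior is incompressible. For a hyperbolic
knot of this kind, Wu [Wu1] showed that all nontrivial surgeries are
laminar, and that they are hyperbolic if one of the two tangle spaces
has incompressible boundary. Lidman, Moore and Zibrowius [LMZ] showed
that none of them is an L-space. The case left over is that both tangle
spaces are handlebodies. It was settled for arborescent knots in [Wu2],
where exactly three exceptional surgeries were found, and for
alternating knots in [IM]. We settle it in general.

Let $\sigma_1,\sigma_2$ be the right-handed generators of the 3-string
braid group. For odd $m$, let $W_m$ be the 2-string tangle obtained from
the braid $(\sigma_1\sigma_2\sigma_1)^m$ by joining its third top
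endpoint to its third bottom endpoint, with an arc passing to the right
of the braid. Draw $W_m$ and $W_n$ side by side, turn $W_n$ through a
right angle in the plane, and join the two tangles in the usual way by
four arcs without crossings. The result is a knot, which we call
$K_{m,n}$. We write $K(r)$ for the result of surgery on $K$ along a
slope $r$, and always assume that $r$ is not the meridian.

\begin{thm} Let $K\subset S^3$ be a hyperbolic knot with an essential
Conway sphere.

(1) $K$ has no Seifert fibered surgery.

(2) $K(r)$ is hyperbolic unless $K=K_{m,n}$ and $r=(m+n)/2$, for some
odd integers $m,n$ with $|m|,|n|\ge3$.
\end{thm}

All the exceptions allowed by (2) do occur.

\begin{thm} Let $m,n$ be odd, with $|m|,|n|\ge 3$. Then $K_{m,n}$ is
hyperbolic, has an essential Conway sphere, and has exactly one
exceptional slope, namely $(m+n)/2$. The surgered manifold is the union,
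along an incompressible torus, of the figure-eight knot exterior and a
Seifert fibered space over the disk with two singular fibers of orders
$|m|$ and $|n|$. Two such knots $K_{m,n}$ and $K_{m',n'}$ are isotopic
if and only if $\{m,n\}=\{m',n'\}$.
\end{thm}

To compare this with [Wu4], say that $K$ is a {\it cyclic union\/} of
tangles $T_1,T_2,T_3$ if $(S^3,K)$ is cut into these tangles by three
disks with a common boundary $C$, each meeting $K$ twice. Let $2q_i$ be
the least number of points in which $C$ meets a disk that compresses the
punctured boundary sphere of $T_i$ in its tangle space. Put $q_i=\infty$
if there is no such disk. For a rational tangle, $q_i$ is the usual
denominator.

\begin{cor} Suppose a hyperbolic knot $K$ is a cyclic union of three
tangles with $2\le q_i\le\infty$. If one of the tangles is not rational,
then $K$ has no Seifert fibered surgery and at most one exceptional
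surgery. Hence, whatever the tangles are, $K$ has no Seifert fibered
surgery when $\frac1{q_1-1}+\frac1{q_2-1}+\frac1{q_3-1}\le1$.
\end{cor}

Combined with the results on arborescent knots cited above, the next
corollary completes the classification of exceptional surgeries on
hyperbolic knots whose double branched covers are not hyperbolic.

\begin{cor} If a hyperbolic knot has an exceptional surgery, then either
its double branched cover is hyperbolic, or it is a 2-bridge knot, a
Montesinos knot of length 3, or one of the knots of Theorem 1.2.
\end{cor}

The three knots of [Wu2] are $K_{3,3}$, $K_{3,-3}$ and $K_{-3,-3}$, and
the other knots of Theorem 1.2 are not arborescent; see Remark 7.2. The
torus we construct meets the core of the surgery four times.
Eudave-Mu\~noz [EM] constructed an infinite family of knots with such
tori, and we have not compared the two families.

Several of our tools are due to Wu. The choice of a preferred string in
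each tangle (Lemma 2.3) and the branched surface of Section 4 follow
[Wu1]. Small Seifert fibered surgeries are then excluded by Brittenham's
criterion, as in [BW, Wu2], so that step is a short adaptation of known
arguments. The count in Lemma 6.1 is the index count of [Wu2], which is
a case of the angled Euler number of [Wu4]. The main new work is in
Sections 3, 5 and 6. The proofs in [Wu2, Wu4] cut a surface into
standard disks in rational tangles, and no such decomposition is
available here. Instead we recover each tangle from a single disk, and
the gluing map from a single boundary curve of a punctured torus.

Section 2 fixes notation. Section 3 classifies the small disks in a
tangle space and characterizes $W_m$. Section 4 rules out reducible and
small Seifert fibered surgeries. Section 5 constructs the toroidal
surgery on $K_{m,n}$, and Section 6 shows that there are no others. The
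statements above are deduced in Section 7.

\section{Preliminaries}

Curves and surfaces are embedded and meet transversely. We write $N(Y)$
for a regular neighborhood of $Y$ and $|Y|$ for its number of
components. The exterior of $K$ is $E(K)$, and $K(r)=E(K)\cup J$, where
$J$ is a solid torus.

A {\it tangle\/} $T$ consists of a 3-ball $B$ and two disjoint properly
embedded arcs $\alpha,\beta$, its {\it strings}. The {\it tangle
space\/} $X=B-\Int N(\alpha\cup\beta)$ is irreducible. Its boundary is
the union of a 4-punctured sphere $P\subset\bdd B$ and two annuli, the
{\it tubes\/} of $\alpha$ and $\beta$. Denote the cores of the tubes by
$a$ and $b$. They form a basis of $H_1(X)$. Let $X[b]$ be the result of
attaching a 2-handle to $X$ along $b$. This is the exterior of the knot
obtained by closing $\alpha$ with an arc on $\bdd B$. The tangle is {\it
essential\/} if $P$ is incompressible in $X$. Thus a Conway sphere is
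essential exactly when the tangles on its two sides are. A properly
embedded disk in $X$ is {\it essential\/} if its boundary is nontrivial
on $\bdd X$.

A closed curve on $\bdd X$ is {\it tight\/} if it is a nontrivial curve
in $P$, or if $\bdd P$ cuts it into essential arcs of $P$ and of the
tubes. We take each arc in a tube to cross the core once. We use the
following standard consequences of the bigon criterion. A tight curve is
nontrivial on $\bdd X$ and meets each of $a,b$ minimally. If two systems
of disjoint tight curves are isotopic, and every component crosses a
tube, then they are related by an isotopy preserving $P$ and each tube.

\begin{defn} {\rm A tangle with named strings $\alpha,\beta$ is {\em
marked\/} if every essential disk in $X$ meets $b$ at least twice.}
\end{defn}

If a disk meets $b$ exactly once, then two parallel copies of it, banded
together along $b$, form an essential disk missing $b$. Hence $T$ is
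marked if and only if $\bdd X-b$ is incompressible. A marked tangle is
essential.

\begin{lemma} If $X$ is a handlebody and $\bdd X-b$ is compressible,
then $X[b]$ is a solid torus.
\end{lemma}

\proof An essential disk missing $b$ cuts $X$ into one or two solid
tori. So $X$ is obtained from a solid torus $V$, with $b\subset\bdd V$,
by attaching a 1-handle away from $b$. Since $b$ is primitive in
$H_1(X)$, it generates $H_1(V)$. Thus $V[b]$ is a ball and $X[b]$ is a
solid torus. \qed

\begin{lemma} Let $T$ be one of the tangles cut off by an essential
Conway sphere of a hyperbolic knot $K$.

(1) If $X$ contains an essential disk, then $X$ is a handlebody.

(2) The strings can be named so that $T$ is marked.
\end{lemma}

\proof (1) An incompressible torus in $X$ would be incompressible in
$E(K)$, hence boundary parallel. Then $P$ would lie in a collar of $\bdd
E(K)$, which is impossible because $\pi_1(P)$ is nonabelian and injects
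into $\pi_1(E(K))$. So there is no such torus. An essential disk cuts
$X$ into one or two irreducible pieces, each bounded by a torus, and it
follows that these pieces are solid tori.

(2) Otherwise $\bdd X-a$ and $\bdd X-b$ are both compressible. By (1)
and Lemma 2.2, the manifolds $X$, $X[a]$, $X[b]$ and $X[a][b]=B$ are
then all handlebodies. Gordon [Go] proved that if attaching 2-handles
along every subset of a set of $g$ disjoint curves on a genus $g$
handlebody gives a handlebody, then the curves are geometrically dual to
a system of meridian disks. So some disk meets $a$ once and misses $b$.
Two copies of it banded along $a$ give a compression of $P$, a
contradiction. \qed

When $(S^3,K)$ is the union of two marked tangles $T_1,T_2$, we use the
notation $X_i,\alpha_i,\beta_i,a_i,b_i$, so that $E(K)=X_1\cup_P X_2$. We
orient $K$ so that it runs through the strings in the cyclic order
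$\alpha_1,\alpha_2,\beta_1,\beta_2$.

\section{Disks in tangle spaces}

We need a second description of $W_m$. The three strings of
$(\sigma_1\sigma_2\sigma_1)^m$ are the edges and the center line of a
ribbon with $m$ right-handed half twists. Closing the braid turns the
ribbon into a M\"obius band $R$, whose core is unknotted and whose
boundary is the $(2,m)$ torus knot. In the flat closing part of $R$,
take a straight segment $\epsilon$ from the first string to the second.
Then $W_m$ has ball $B=S^3-\Int N(\epsilon)$. Its string $\alpha$ lies on
$\bdd R$ and its string $\beta$ lies on the core.

The projection plane meets $\bdd B$ in a circle through the four
endpoints, which we call the {\it equator}. It meets $P$ in four arcs
$e,g,f,g'$, in cyclic order. Here $e$ joins the two ends of $\alpha$,
and $f$ joins the two ends of $\beta$.

Cutting $R$ along its core gives an annulus with $\epsilon$ as a
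spanning arc. Hence $D_0=R\cap X$ is a disk, the {\it standard disk}.
Its boundary runs successively along
$$\alpha,\ g,\ \beta,\ f,\ \beta,\ g',$$
and the two passes along $\beta$ have the same direction. Extend $R$
slightly beyond its boundary until it reaches $\bdd X$. The new boundary
is the {\it standard curve\/} $c$. It consists of $e$ and one arc in the
tube of $\alpha$, and it is disjoint from $\bdd D_0$ and from $b$. Both
$\bdd D_0$ and $c$ are tight. Reflection in the projection plane takes
$W_m$ to $W_{-m}$ and respects all of this structure.

\begin{lemma} Let $T=W_m$ with $|m|\ge3$. Then $X$ cut along $D_0$ is a
solid torus in which $c$ has winding number $|m|$. Moreover $X$ is a
handlebody and $T$ is marked.
\end{lemma}

\proof The cut manifold is the exterior of $R$, which is a solid torus.
The winding number of $c$ is the absolute value of its linking number
with the core of $R$, which is $|m|$. In particular $X$ is a handlebody.
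Since $X[b]$ is the exterior of the $(2,m)$ torus knot, Lemma 2.2 shows
that $T$ is marked. \qed

\begin{defn} {\rm (1) A {\em type\/} is one of the three partitions of
the four circles of $\bdd P$ into two pairs. The type of an arc in $P$
joining two different circles is the partition in which those circles
are paired. The {\em string type\/} of $T$ pairs the two ends of each
tube.

(2) A tight curve is a {\em square\/} if it passes through the tubes
four times, in the order $\alpha,\beta,\alpha,\beta$, and its two passes
through each tube have opposite directions.}
\end{defn}

With suitable names $\alpha^\pm,\beta^\pm$ for the ends of the tubes,
the successive arcs of a square in $P$ join $\alpha^+$ to $\beta^-$,
$\beta^+$ to $\alpha^+$, $\alpha^-$ to $\beta^+$, and $\beta^-$ to
$\alpha^-$. Thus they alternate between the two types other than the
string type, and each circle of $\bdd P$ meets one arc of each of these
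two types. The four arcs cut $P$ into two disks.

In the rest of this section $T$ is a marked tangle and $X$ is a
handlebody.

\begin{lemma} Let $D\subset X$ be a disk with tight boundary and
$|D\cap b|=2$.

(1) If $D$ is nonseparating, then $|D\cap a|$ is odd.

(2) If $D$ is separating, then $|D\cap a|\ge2$, and in case of equality
$\bdd D$ is a square.
\end{lemma}

\proof (1) Intersection with $D$ defines a nonzero map $H_1(X)\to\mathbb
Z/2$. It vanishes on $b$, so it does not vanish on $a$.

(2) The disk cuts $X$ into solid tori $V_1,V_2$, and cuts $\bdd X$ into
once punctured tori $F_1,F_2$. The curve $b$ meets each $F_j$ in one
essential arc. Suppose that $a$ misses $D$, say $a\subset F_1$. Being
primitive in $H_1(X)$, it is a longitude of $V_1$. The arc $b\cap F_1$
closes up across $D$ to an essential curve on $\bdd V_1$ disjoint from
$a$, which is therefore also a longitude. So a meridian disk of $V_1$
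disjoint from $D$ meets $b$ just once, contrary to the marking. As
$|D\cap a|$ is even, it is at least 2.

Suppose it equals 2. Two disjoint essential arcs on a once punctured
torus are parallel unless their endpoints alternate. If the points of
$a$ and $b$ did not alternate on $\bdd D$, the rectangles between $a$
and $b$ in $F_1$ and $F_2$ would form an annulus with boundary $a\cup
b$. This contradicts their independence in $H_1(X)$. So the points
alternate. Since $\bdd D$ separates, it crosses each of $a,b$ once in
each direction. \qed

\begin{lemma} Let $D\subset X$ be a disk with tight boundary, such that
$|D\cap a|=1$ and $|D\cap b|=2$.

(1) For some odd $m$ with $|m|\ge3$, there is an orientation preserving
homeomorphism $T\to W_m$ which respects the names of the strings and
takes $D$ to $D_0$.

(2) A tight curve disjoint from $D\cup b$ is isotopic to $c$.

(3) If $D'$ is a disk with tight boundary, disjoint from $D$, and
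$|D'\cap b|=2$, then $\bdd D'$ is isotopic to $\bdd D$ or is a square.
\end{lemma}

\proof (1) Cutting $X$ along $D$ gives a solid torus $V$ with two copies
$D^\pm$ of $D$ on its boundary. The curve $a$ becomes an arc $a'$
joining $D^-$ to $D^+$, and $b$ becomes two arcs $b',b''$. Regard
$D^\pm$ as the vertices, and the three arcs as the edges, of a graph
$\Theta$ on $\bdd V$.

Suppose that $b$ crosses $D$ once in each direction. Then $b',b''$ are
disjoint loops, one at each vertex. If either is trivial on $\bdd V$,
then an innermost one gives a bigon between $b$ and $\bdd D$,
contradicting tightness. So they are parallel essential loops. But then
$[b]\in 2H_1(X)$, which is also impossible.

Hence we may orient $a$ and $b$ so that all three edges run from $D^-$
to $D^+$. Let $k',k''\in H_1(V)=\mathbb Z$ be the classes of the cycles
$\lambda'=b'-a'$ and $\lambda''=b''-a'$. In $H_1(X)=\mathbb Z[a]\oplus
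H_1(V)$ we have $[b]=(2,k'+k'')$. Since $a,b$ form a basis,
$k'+k''=\pm1$. Choose the generator of $H_1(V)$ and the names of
$b',b''$ so that
$$k'=k,\qquad k''=1-k,\qquad k\ge1.$$
The simple closed curve $\ell=b'-b''$ has winding number $2k-1$ in $V$.
If $k=1$, then some meridian disk of $V$ misses $D^\pm$ and meets $b$
once, contrary to the marking. Thus $k\ge2$.

We claim that $k$ determines $(X,a,b,D)$ up to homeomorphism. The
numbers $k$ and $1-k$ are nonzero and have different absolute values, so
the simple closed curves $\lambda',\lambda''$ are essential and not
parallel on $\bdd V$. They can be perturbed to meet at most once. Hence
they form a basis of $H_1(\bdd V)$, and the complement of $\Theta$ is a
disk. Of the four choices of cyclic orders at the two vertices of
$\Theta$, two give a planar neighborhood, and the other two differ only
by a reversal of orientation. So the labeled pair $(\bdd V,\Theta)$ is
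unique up to homeomorphism. The meridian of $V$ is the class
$(k-1)\lambda'+k\lambda''$, so $k$ determines $(V,\Theta)$. Finally, the
gluing $D^+\to D^-$ matches the ends of $a',b',b''$ with those of
$a',b'',b'$ respectively, because $b$ is connected. A homeomorphism of
disks is determined up to isotopy by its values at three boundary
points. This proves the claim.

By Lemma 3.1 all of this applies to $W_m$ and $D_0$ when $|m|\ge3$.
There $c$ is disjoint from $\ell$, hence parallel to it, so $2k-1=|m|$.
Thus in general $(X,a,b,D)$ is homeomorphic to the corresponding
quadruple for $W_{2k-1}$. The homeomorphism extends over the 2-handles
attached along $a$ and $b$, whose cocores are the strings. If it
reverses orientation, compose it with the reflection onto $W_{1-2k}$.

(2) Such a curve lies in the open annulus $\bdd V-(\ell\cup D^+\cup
D^-)$ and is nontrivial there. The same is true of $c$.

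(3) The curve $\bdd D'$ meets $\ell$ twice, and $\ell$ has winding
number at least 3. So $\bdd D'$ is not a meridian of $V$, and it bounds
a disk $Z\subset\bdd V$. Since $D'$ is essential in $X$, the disk $Z$
contains at least one of $D^\pm$. If it contains just one, then $\bdd
D'$ is isotopic to $\bdd D$. If it contains both, then the single arc
$\ell\cap Z$ contains one of $b',b''$, say $b'$. In that case $\bdd D'$
is isotopic to the boundary of a neighborhood of $D^+\cup b'\cup D^-$,
which separates $\bdd X$ and meets $a$ twice. Now apply Lemma 3.3(2).
\qed

\begin{prop} Let $F\subset X$ be a disjoint union of disks and annuli
with tight boundary. Suppose that each disk meets $b$ twice, that the
annuli miss $b$, and that $|F\cap a|=|F\cap b|=N>0$. Then there are
integers $h,s\ge0$ with $2h+2s=N$ such that $\bdd F$ consists of $s$
squares and $2h$ other curves. If $h>0$, then $T$ can be identified,
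preserving orientation and names, with some $W_m$, $|m|\ge3$, so that
$h$ of these other curves are isotopic to $\bdd D_0$ and $h$ are
isotopic to $c$.
\end{prop}

\proof There are $N/2$ disks. Suppose first that none meets $a$ exactly
once. By Lemma 3.3 each meets $a$ at least twice. Hence each meets $a$
exactly twice and is bounded by a square, and the annuli miss $a$. The
boundary of an annulus would then lie in $P$ and miss a square, so it
would be trivial. Thus there are no annuli, and we take $h=0$.

Otherwise apply Lemma 3.4 to a disk of $F$ which meets $a$ once. It
shows that $\bdd F$ consists of $h>0$ curves isotopic to $\bdd D_0$,
some number $h'$ of curves isotopic to $c$, and $s$ squares. Counting
intersections with $b$ and with $a$ gives $N=2h+2s=h+h'+2s$. So $h'=h$.
\qed

\section{Branched surfaces}

We use the terminology of [GO] and the following two results. Let
$\Sigma$ be a branched surface in a closed orientable 3-manifold $M$,
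with exterior $Z=M-\Int N(\Sigma)$.

(A) Suppose that $Z$ is irreducible and contains no monogon, that the
horizontal boundary is incompressible in $Z$ and has no sphere
component, that $\Sigma$ carries no torus, and that $\Sigma$ has no
trivial bubble and no sink disk. Then $\Sigma$ has no disk of contact
and fully carries an essential lamination [Li, Theorem 1 and Corollary
2.3]. So $\Sigma$ is essential, and $M$ is irreducible [GO].

(B) Suppose that $\Sigma$ is essential and that $M$ is {\it small
Seifert fibered}, that is, fibered over $S^2$ with at most three
singular fibers. Then each component of $Z$ is an $I$-bundle over a
compact surface $G$, whose vertical boundary is the part over $\bdd G$.
This is [Br, Corollary 4]; see also [BW, Section 3].

\begin{prop} If $K$ is a hyperbolic knot with an essential Conway
sphere, then $K(r)$ is irreducible and is not small Seifert fibered.
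\end{prop}

\proof Mark the two tangles, using Lemma 2.3. The 2-complex
$\Sigma=P\cup\bdd E(K)$ cuts $K(r)$ into $X_1$, $X_2$ and $J$, and all
three regions meet along each circle of $\bdd P$. We make $\Sigma$ a
branched surface by choosing, at each circle, the region that contains
the cusp. The choices are listed below, together with the branch
equations for a system of weights $w$ on $P$ and the tubes.
$$
\begin{array}{c|c|c}
\mbox{circle between} & \mbox{cusp in} & \mbox{branch equation}\\ \hline
\alpha_1,\ \alpha_2 & J & w(P)=w(\alpha_1)+w(\alpha_2)\\
\alpha_2,\ \beta_1 & X_1 & w(\alpha_2)=w(P)+w(\beta_1)\\
\beta_1,\ \beta_2 & J & w(P)=w(\beta_1)+w(\beta_2)\\
\beta_2,\ \alpha_1 & X_2 & w(\alpha_1)=w(P)+w(\beta_2)
\end{array}
$$
The equations give $w(P)=3w(P)$, so their only nonnegative solution is
zero, and $\Sigma$ carries no closed surface. No branch is a disk and no
complementary region is a ball. Hence there are no sink disks and no
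trivial bubbles.

The components of the exterior are irreducible. Two of them are copies
of the $X_i$, each with one vertical annulus, whose core is parallel to
$b_i$. Since $T_i$ is marked, these have incompressible horizontal
boundary and no monogon. The third is a copy of $J$ with two vertical
annuli, whose cores are meridians of $K$. As $r$ is not the meridian,
the two horizontal annuli are incompressible in $J$. There is no monogon
in $J$, because any closed curve on $\bdd J$ crosses the pair of
vertical annuli an even number of times. By (A), $\Sigma$ is essential
and $K(r)$ is irreducible.

If $K(r)$ were small Seifert fibered, then by (B) $X_1$ would be an
$I$-bundle over a surface $G$ with $\chi(G)=-1$ and $\bdd G=b_1$. As
$b_1$ does not separate $\bdd X_1$, the surface $G$ would be a once
punctured Klein bottle. Capping it off with a meridian disk of
$N(\beta_1)$ would give a Klein bottle in $S^3$, which is impossible.
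\qed

\section{The knots $K_{m,n}$}

In this section $m,n$ are odd and $|m|,|n|\ge3$. We put $T_1=W_m$ and
$T_2=W_n$, and denote their standard disks and curves by $D_i$ and
$c_i$. Let $\gamma_i=\bdd D_i\cup c_i$. This meets $P$ in the four arcs
of the equator of $T_i$, and meets each tube of $T_i$ in two arcs.

\begin{lemma} Suppose a knot $K$ is obtained by gluing $T_1$ to $T_2$ by
an orientation reversing map that matches their equators. Then $K$ is
isotopic to $K_{m,n}$, and $(\gamma_1\cup\gamma_2)\cap\bdd E(K)$
consists of two curves of slope $(m+n)/2$.
\end{lemma}

\proof Because $K$ is connected, the arc $e$ of $T_1$ is glued to $g$ or
$g'$ of $T_2$. It may be glued in either direction, and these choices
determine the map up to isotopy. Each $W_m$ has an orientation
preserving symmetry, the rotation of $R$ by $\pi$ about the line through
$\epsilon$. This symmetry preserves $D_0$ and $c$, reverses $e$, and
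interchanges $g$ and $g'$. So the four gluings are equivalent, and we
may use the diagram that defines $K_{m,n}$.

The two arcs of $\gamma_i$ on a tube are the edges of a narrow band
along the string, contained in the extended M\"obius band. The four
narrow bands meet the Conway sphere along the equator, so they join to
form a closed band $A$ with core $K$, and $\bdd
A=(\gamma_1\cup\gamma_2)\cap\bdd E(K)$.

Each tangle joins the two top endpoints of the other tangle to one
another. So in each braid the two outer strings, which belong to
$\alpha_i$, run in one direction, and the middle string runs in the
other. A factor $\sigma_1\sigma_2\sigma_1$ therefore contributes
$1-1-1=-1$ to the writhe of $K$. It also gives $A$ three right-handed
half twists relative to the plane, one on each string. The inverse
factor has the opposite effect. The total number $3(m+n)$ of half twists
is even, so $A$ is an annulus, and its boundary slope is
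$-(m+n)+\frac32(m+n)=(m+n)/2$. \qed

\begin{lemma} $K=K_{m,n}$ is hyperbolic, and its defining Conway sphere
is essential.
\end{lemma}

\proof The sphere is essential by Lemma 3.1. An incompressible and
$\bdd$-incompressible orientable surface with boundary in the exterior
of a trivial knot or a torus knot is an annulus or has longitudinal
slope. So the existence of $P$ shows that $K$ is neither. By Thurston's
hyperbolization theorem it remains to show that every incompressible
torus $Z\subset E(K)$ is boundary parallel.

Isotope $Z$ to meet $P$ minimally. As the $X_i$ are handlebodies, $P$
cuts $Z$ into incompressible annuli. Let $A\subset X_i$ be one of them.
In $H_1(X_i)$ a peripheral curve of $P$ represents $\pm a_i$ or $\pm
b_i$, and any other nontrivial curve of $P$ represents $0$ or $\pm
a_i\pm b_i$. The two curves of $\bdd A$ are disjoint and homologous.
Hence either they are parallel in $P$, or they surround the two ends of
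one string. In both cases they cobound an annulus $A'\subset\bdd X_i$.

The torus $A\cup A'$ bounds a submanifold $U$ of $X_i$. Its fundamental
group injects into a free group, so $U$ is a solid torus. The winding
number of $A'$ in $U$ is not zero, since $A$ is incompressible. A
boundary curve of $A'$ bounds a disk in the ball of the other tangle, so
a winding number greater than 1 would produce a punctured lens space in
$S^3$. Thus $A$ is parallel to $A'$.

By minimality $A'$ is not contained in $P$. So every annulus of $Z$ runs
parallel to a tube. The innermost of these annuli join up to a boundary
parallel torus, which must be all of $Z$. \qed

\begin{prop} The manifold $M=K_{m,n}((m+n)/2)$ is the union of $M_1$ and
$M_2$ along an incompressible torus, where $M_1$ is Seifert fibered over
the disk with two singular fibers of orders $|m|,|n|$, and $M_2$ is the
figure-eight knot exterior. In particular $M$ is neither hyperbolic nor
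Seifert fibered.
\end{prop}

\proof The two curves in Lemma 5.1 bound disjoint meridian disks of $J$.
Let $F$ be the union of these disks with $D_1$ and $D_2$. The arcs $e,f$
of each tangle are the arcs $g,g'$ of the other. So every arc of
$\gamma_1\cup\gamma_2$ lies on two of the four disks, except that the
arcs of $c_1\cup c_2$ lie on only one. Thus $F$ is a connected surface
with boundary $c_1\cup c_2$. It has 8 vertices, 12 edges and 4 faces, so
it is an annulus.

Thicken $F$ to $F\times I$, meeting $X_i$ in the union of $D_i\times I$
and an annulus $C_i=c_i\times I\subset\bdd X_i$. Let $V_i$ be the solid
torus obtained from $X_i$ by removing $D_i\times I$. Push the interior
of the annulus $C_i'=\bdd V_i-\Int C_i$ into $V_i$. This cuts $V_i$ into
a solid torus $U_i$ containing $C_i$, and a region $Y_i$ which
deformation retracts to $C_i'$. Put
$$M_1=U_1\cup(F\times I)\cup U_2 .$$
By Lemma 3.1, $C_1$ and $C_2$ have winding numbers $|m|$ and $|n|$ in
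$U_1$ and $U_2$. So $M_1$ is Seifert fibered as stated, and its boundary
is a torus which is incompressible in $M_1$.

Let $M_2$ be the closure of $M-M_1$. It consists of $Y_1\cup Y_2$ and
two 2-handles coming from $J$. We compute its fundamental group.
Removing $F\times I$ from $P$ leaves two disks, which we regard as
vertices $v,v'$. Removing it from a tube leaves two strips, which we
regard as edges, oriented as $K$ is. The annulus $C_i'$ is the union of
the two vertices, four of the edges, and two copies of $D_i$. Hence
$M_2$ is homotopy equivalent to a complex with two vertices, eight edges
and six 2-cells.

Each side of $c_i$ runs over one vertex and one strip of $\alpha_i$, and
the two sides use different vertices. So these strips are a loop $u_i$
at $v$ and a loop $u_i'$ at $v'$. Since $\bdd X_i-\gamma_i$ is
connected, some strip of $\beta_i$ joins the two vertices. At each end
of a tube, one strip is attached to $v$ and the other to $v'$. So the
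strips of $\beta_i$ are an edge $x_i$ from $v$ to $v'$ and an edge $y_i$
from $v'$ to $v$.

The arc $g$ of $T_i$ joins the same two endpoints as a string of the
other tangle. Therefore $\bdd D_i$ can be oriented to agree with $K$ on
all three of its passes $\alpha_i,\beta_i,\beta_i$. The 2-handles follow
$K$ along $\alpha_1,\alpha_2,\beta_1,\beta_2$. Reading each of these
paths once from $v$ and once from $v'$ gives the six relations
$$u_ix_iy_i=1,\quad u_i'y_ix_i=1\quad(i=1,2),\qquad
u_1u_2x_1y_2=1,\quad u_1'u_2'y_1x_2=1 .$$
Eliminating the loops leaves
$$x_1y_2=x_2y_2x_1y_1,\qquad y_1x_2=y_2x_2y_1x_1 .$$
Collapse the edge $x_1$, and write $x=x_2$, $y=y_2$. The first relation
gives $y_1=y^{-1}x^{-1}y$, and the second becomes
$y^{-1}x^{-1}yx=yxy^{-1}x^{-1}y$. With $z=x^{-1}yx$ we obtain
$$\pi_1(M_2)=\langle\, x,y,z \mid xzx^{-1}=y,\ \
xyx^{-1}=yz^{-1}y^2\,\rangle .$$
This is the mapping torus of an automorphism of the free group $\langle
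z,y\rangle$, which acts on homology by
$\left(\begin{smallmatrix}0&-1\\1&3\end{smallmatrix}\right)$. That is
the matrix of the figure-eight monodromy
$\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ in the basis
$(1,0),(2,1)$. An outer automorphism of a free group of rank two is
determined by its action on homology. So $\pi_1(M_2)$ is the
figure-eight knot group.

This group has no infinite cyclic free factor, so $\bdd M_2$ is
incompressible in $M_2$, and hence in $M$. By Lemma 5.2 and Proposition
4.1, $M$ is irreducible, and therefore so is $M_2$. Every $\mathbb Z^2$
subgroup of the figure-eight knot group is peripheral, so our
isomorphism respects the peripheral structure. By Waldhausen's theorem
[Wa], $M_2$ is the figure-eight knot exterior. Thus $M_1\cup M_2$ is the
JSJ decomposition of $M$, and it has a hyperbolic piece. \qed

\section{Intersection graphs}

Let $K$ be a hyperbolic knot which is the union of two marked tangles
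$T_1,T_2$, and suppose that $K(r)$ contains an incompressible torus.
Choose such a torus $\hat Q$ meeting $J$ in the least possible number
$k$ of meridian disks. Then $k>0$, since $K$ is hyperbolic. By
minimality, $Q=\hat Q\cap E(K)$ is incompressible and
$\bdd$-incompressible. We may therefore isotope $Q$ so that $\bdd Q$
meets $\bdd P$ minimally and no component of $Q\cap P$ is trivial on
$P$.

The disks of $\hat Q\cap J$ are the vertices of a graph on $\hat Q$,
whose {\it edges\/} are the arcs of $Q\cap P$. The components of the
surfaces $Q\cap X_i$ are its {\it faces}, and the arcs of $\bdd Q$ in the
tubes are its {\it corners}. Every face has tight boundary. Let $d\ge1$
be the distance from $r$ to the meridian, and put $N=kd$. There are $N$
corners in each tube, and $2N$ edges.

\begin{lemma} We have $d=1$. Each face in $X_i$ is either a disk meeting
$b_i$ twice or an annulus missing $b_i$.
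\end{lemma}

\proof For a face $\sigma\subset X_i$, put
$\iota(\sigma)=\chi(\sigma)-\frac12|\sigma\cap b_i|$. A disk face is
essential, so the marking gives $\iota(\sigma)\le0$ for every face.
Cutting $Q$ along $2N$ arcs and some circles shows that
$\sum\chi(\sigma)=2N-k$. Hence
$$\sum\iota(\sigma)=(2N-k)-N=k(d-1)\ge0 .$$
So $d=1$ and $\iota(\sigma)=0$ for all $\sigma$. As the faces are
orientable, the lemma follows. \qed

\begin{prop} There are odd integers $m,n$ with $|m|,|n|\ge3$ such that
$T_1\cong W_m$ and $T_2\cong W_n$, preserving orientations and the names
of the strings. Moreover $K=K_{m,n}$ and $r=(m+n)/2$.
\end{prop}

\proof By Lemma 6.1 each $X_i$ contains a disk face, so it is a
handlebody by Lemma 2.3. Proposition 3.5 now applies to $Q\cap X_i$, and
gives integers $h_i,s_i$ with $2h_i+2s_i=N$. In particular every edge
joins two different circles of $\bdd P$, and so has a type.

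The string types of $T_1$ and $T_2$ differ, because $K$ is connected.
Call them 1 and 2, and call the remaining type 3. Let $\omega_j$ be the
number of edges of type $j$. We count these from the side $X_i$. The
edges of type $i$ are the copies of $e$ and $f$, so
$$\omega_i=2h_i\qquad(i=1,2).$$
If $h_i=0$, each of the other two types occurs $N$ times. If $h_i>0$,
the common type of the arcs $g,g'$ of $T_i$ occurs $2h_i+2s_i=N$ times,
and the last type occurs $2s_i<N$ times.

\medskip
{\sc Case 1.} {\em $\omega_3=N$.}

By the count above, the arcs $g,g'$ of $T_i$ have type 3 whenever
$h_i>0$. Let $\{i,j\}=\{1,2\}$. The types of the two edges adjacent to a
corner in $X_i$ depend on the curve of $\bdd(Q\cap X_i)$ containing the
corner, as follows.
$$
\begin{array}{c|c|c}
\mbox{curve} & \mbox{corner on }\alpha_i & \mbox{corner on }\beta_i\\ \hline
\mbox{copy of }\bdd D_0 & 3\mbox{ and }3 & 3\mbox{ and }i\\
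\mbox{copy of }c & i\mbox{ and }i & \mbox{none}\\
\mbox{square} & 3\mbox{ and }j & 3\mbox{ and }j
\end{array}
$$
Consider the circle of $\bdd P$ between $\alpha_1$ and $\alpha_2$. Since
$h_1+s_1>0$, there is a copy of $c$ or a square on $\bdd X_1$. Either of
these contains an edge that ends on this circle and is not of type 3.
Interchanging the tangles if necessary, assume that it has type 1.

Start at the endpoint of this edge and follow $\bdd Q$ through the tubes
of $\alpha_1,\beta_2,\beta_1,\alpha_2$, in that order. By the table, the
edge reached after $\alpha_1$ has type 1. The edge reached after
$\beta_2$ then has type 3, and so the edge reached after $\beta_1$ does
not have type 3. Since $d=1$, the corner on $\alpha_2$ leads back to the
starting point. Thus a corner on $\alpha_2$ lies between an edge of type
1 and an edge not of type 3. The table contains no such corner, so this
case does not occur.

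\medskip
{\sc Case 2.} {\em $\omega_3\ne N$.}

For each $i$, some type other than $i$ occurs exactly $N$ times. Hence
$\omega_1=\omega_2=N$, which gives $h_1=h_2=N/2$ and $s_1=s_2=0$. By
Proposition 3.5 we may identify $T_1$ with some $W_m$ and $T_2$ with
some $W_n$. After isotopies preserving $P$ and the tubes, $\bdd(Q\cap
X_i)$ consists of $N/2$ parallel copies of $\gamma_i=\bdd D_i\cup c_i$,
lying in a regular neighborhood $L_i$ of $\gamma_i$ on $\bdd X_i$.

Each of $L_1\cap P$ and $L_2\cap P$ consists of four rectangles, one
around each family of parallel edges. We may therefore adjust the
identifications so that these rectangles agree and the two equators
coincide. By Lemma 5.1, $K=K_{m,n}$, and $(L_1\cup L_2)\cap\bdd E(K)$ is
a pair of annuli of slope $(m+n)/2$. These annuli contain $\bdd Q$, so
$r=(m+n)/2$. \qed

\section{Proof of the main theorems}

\noindent {\bf Proof of Theorem 1.1.} Mark the tangles by Lemma 2.3, and
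suppose that $K(r)$ is not hyperbolic. By Perelman's geometrization
theorem it is reducible, is small Seifert fibered, or contains an
incompressible torus. Proposition 4.1 excludes the first two
possibilities, so Proposition 6.2 gives (2). A Seifert fibered manifold
is not hyperbolic, so (1) follows from (2) and Proposition 5.3. \qed

\noindent {\bf Proof of Theorem 1.2.} In view of Lemma 5.2 and
Proposition 5.3, only the two uniqueness statements remain. Let $r$ be
an exceptional slope of $K_{m,n}$. As above, the surgered manifold
contains an incompressible torus. Apply Proposition 6.2 to the defining
tangles. It gives $W_m\cong W_{m'}$, $W_n\cong W_{n'}$ and $r=(m'+n')/2$
for some $m',n'$. The string $\alpha$ of $W_m$ closes up to the $(2,m)$
torus knot, and the homeomorphisms preserve orientation. So $m'=m$ and
$n'=n$.

Now suppose $K_{m,n}$ is isotopic to $K_{m',n'}$. Comparing exceptional
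slopes gives $m+n=m'+n'$. Comparing the Seifert fibered pieces of the
surgered manifolds gives $\{|m|,|n|\}=\{|m'|,|n'|\}$. These two
equalities imply $\{m,n\}=\{m',n'\}$. Conversely, $K_{m,n}=K_{n,m}$ by
Lemma 5.1. \qed

For Corollary 1.3 we need a standard fact about sums of tangles.

\begin{lemma} In a cyclic union, if $q_2,q_3\ge2$, then the tangle
$T_2\cup T_3$ is essential.
\end{lemma}

\proof Let $P_j$ be the punctured sphere of $T_j$, let $P'$ be that of
$T_2\cup T_3$, and let $G=P_2\cap P_3$. For $j=2,3$, the hypothesis says
that a curve on $P_j$ which meets $C$ at most twice and bounds a disk in
$X_j$ is trivial on $P_j$.

Suppose $D$ is a compressing disk of $P'$, chosen so that $(|\bdd D\cap
C|,|D\cap G|)$ is lexicographically least. A circle of $D\cap G$
innermost on $D$ would be trivial on some $P_j$, hence on $G$, and we
could reduce $|D\cap G|$. So there are no circles. If $D\cap G$ were
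empty, then $\bdd D$ would likewise be trivial on $P'$. Hence an
outermost arc cuts off a disk of $D$ in some $X_j$, whose boundary
crosses $C$ twice. This boundary bounds a disk on $P_j$, and the half of
that disk lying in $P'$ is a bigon between $\bdd D$ and $C$. This
contradicts the choice of $D$. \qed

\noindent {\bf Proof of Corollary 1.3.} If some $q_i=\infty$, then $T_i$
is essential, and by Lemma 7.1 its boundary is an essential Conway
sphere. Theorems 1.1 and 1.2 then apply.

Suppose instead that all the $q_i$ are finite. A compressing disk
realizing $q_i$ separates the two strings of $T_i$. So $T_i$ is obtained
from a rational tangle of denominator $q_i$ by tying a local knot,
possibly trivial, in each string. Thus $K$ is the connected sum of these
local knots and a Montesinos knot of length 3. The latter is nontrivial
and $K$ is prime, so the local knots are trivial and all three tangles
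are rational. This proves the first assertion.

The second assertion is now reduced to Montesinos knots. For these,
atoroidal Seifert fibered surgeries are excluded by the theorem of [Wu4]
stated in the introduction. Toroidal ones are excluded by the theorem of
Ichihara and Jong [IJ] that the trefoil is the only Montesinos knot with
such a surgery. \qed

\noindent {\bf Proof of Corollary 1.4.} By Theorem 1.1 we may assume that
the knot has no essential Conway sphere. It is a consequence of the
orbifold theorem [BP] that such a hyperbolic knot either has hyperbolic
double branched cover or is a 2-bridge or Montesinos knot; see the proof
of [LMZ, Corollary 1.5]. Montesinos knots of length at least 4 have
essential Conway spheres, and the result follows. \qed

\begin{rem} {\rm By [Wu2, Theorem 1.1], exactly three arborescent knots
have both an essential Conway sphere and an exceptional surgery. Each is
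a union of two essential tangles in which one string is a trefoil arc
and the other is unknotted. By Proposition 6.2 they are $K_{3,3}$,
$K_{3,-3}$ and $K_{-3,-3}$. Our formula gives the slopes $3$, $0$ and
$-3$, in agreement with [Wu2]. By the last assertion of Theorem 1.2,
none of the other knots in that theorem is arborescent.}
\end{rem}

\end{document}
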